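\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Gs}{\mathcal S}
\newcommand{\bH}{\mathbf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Error analysis of finite element methods for evolving surfaces\\ through the singularities of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyze piecewise linear finite element methods for closed surfaces in $\R^3$ that move by mean curvature. The time interval may contain arbitrary singularities and changes of topology. In each time step the velocity is obtained from one linear problem in a trace finite element space on a fixed background mesh. We prove that, up to an exponentially small area and volume, the discrete surface lies between two exact level set flows that start at distance $O(\delta)$ from the initial surface. Here $\delta=\max\{\tau^{1/10},(h^2/\tau)^{1/4}\}$, with mesh size $h$ and time step $\tau$. The constants involve no regularity of the exact solution. The same bound holds for Dziuk's parametric scheme, combined with subdivision and a speed limit. For a fully Eulerian variant with a randomized level set reconstruction, the inclusion holds with no exceptional set, with probability exponentially close to one. For flows with a small singular set, which include all mean convex flows, we also show that the surface measures converge, and that a trace finite element solution of the heat equation on the computed surface converges weakly past the singularities.
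\end{abstract}

\section{Introduction}

Fluid interfaces, grain boundaries and membranes pinch off, merge and disappear. This is a principal reason for discretizing equations on evolving surfaces by \emph{Eulerian} methods, such as the trace finite element method \cite{ORG}, which restricts functions on a fixed volume mesh to the surface. Olshanskii and Reusken \cite{OR} gave the first error analysis of such a method on an evolving surface. Later work covers time stepping variants, higher order and geometric errors \cite{LOX,RS}. In these analyses the surface is \emph{given} and evolves \emph{smoothly}, although the methods perform well in experiments with topological changes \cite{GOR,SR}. For the heat equation in a volume domain, certain prescribed topological transitions have recently been analyzed in \cite{OR25,OR26}. In applications the surface is usually unknown, and its own law of motion produces the singularities.

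The basic model for this situation is mean curvature flow. Finite element methods that compute on a sharp discrete surface go back to Dziuk \cite{Dz}. Their convergence theory, see \cite{KLL,BL,Li}, requires a smooth solution and ends before the first singular time. A surgery procedure for continuing such computations is proposed in \cite{Ko}. Convergence past singularities is known for methods of other kinds, which rely on a discrete comparison principle. Examples are monotone difference schemes \cite{CL,De}, thresholding \cite{Ev} and phase field discretizations \cite{NV}. It is also known for finite elements applied to the regularized level set equation, if the mesh size tends to zero sufficiently fast relative to the regularization parameter \cite{DDE}. We are not aware of a convergence result past singularities, with or without a rate, for a trace or a parametric finite element method.

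We prove such a result, with an algebraic rate. Nothing is assumed about the number or the type of the singularities. The choice $\tau\sim h$ made in \cite{OR} is allowed and gives the rate $h^{1/10}$. Under a smallness assumption on the singular set we then return to the subject of \cite{OR} and prove convergence for a parabolic equation posed on the computed surface.

The analysis uses no comparison principle for discrete surfaces. It rests on two facts. First, a finite element step satisfies a discrete form of Brakke's inequality \cite{Br} for steep exponential weights, with an error \emph{proportional to the weighted area itself}. Second, from any level set solution, however singular, one can construct a smooth weight for which this inequality closes. Several ideas come from earlier work. Approximate Brakke inequalities appear in constructions of weak flows by smoothed curvature \cite{Br,KT,BLMS} and in the analysis of thresholding \cite{LO}. Weights with bounded logarithmic derivatives are used in \cite{Br,KT}. Our second step is a quantitative version of the theorem that a Brakke flow stays inside the level set flow \cite{Il,AS}.

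Section~\ref{sec2} recalls the level set formulation, and section~\ref{sec3} defines the methods. The weighted stability estimate is derived in section~\ref{sec4} and the weight is constructed in section~\ref{sec5}. They are combined in section~\ref{sec6} to give the main error bound. Section~\ref{sec7} treats the fully Eulerian variant. Section~\ref{sec8} concerns surface measures and the heat equation. Limitations and open problems are collected in section~\ref{sec9}.

\section{Problem formulation}\label{sec2}

A smooth closed surface $\Gamma(t)\subset\R^3$ moves by mean curvature if its points travel with the velocity $\bH=\Delta_\Gamma x$. Thus the position vector solves the surface heat equation $\dot x=\Delta_\Gamma x$. Past singularities the evolution is defined by the level set equation
\begin{equation}\label{LS}
U_t=\Big(I-\frac{\nabla U\otimes\nabla U}{|\nabla U|^2}\Big):\nabla^2U\quad\text{in }\R^3\times(0,\infty),\qquad U(\cdot,0)=U_0 .
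\end{equation}
We assume only that $U_0$ is $1$-Lipschitz and equals a positive constant outside a ball. The standard choice is $U_0=\min\{d_0,1\}$, where $d_0$ is the signed distance to the initial surface $\Gamma_0$, negative inside. We set
\[
\Omega(t)=\{U(\cdot,t)<0\},\qquad \Gamma(t)=\{U(\cdot,t)=0\},\qquad \Gs=\bigcup_{0\le t\le T}\Gamma(t)\times\{t\}.
\]
Equation \eqref{LS} is understood in the viscosity sense. We need one half of the definition: if a smooth function $g$ touches a solution from above at a point with $t>0$, then at this point
\begin{equation}\label{visc}
g_t\le (I-e\otimes e):\nabla^2g\quad\text{for some }|e|\le1,\qquad e=\nabla g/|\nabla g|\ \text{ if }\nabla g\ne0 .
\end{equation}
The following facts are from \cite{ES,CGG}.

\begin{lemma}\label{lemU}
Problem \eqref{LS} has a unique bounded continuous viscosity solution that is constant outside a ball. It is $1$-Lipschitz in $x$. For every continuous $F:\R\to\R$, the function $F\circ U$ is again a viscosity solution. An inclusion between compact sublevel sets of two solutions is preserved in time.
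\end{lemma}

A sphere of radius $r$ vanishes after time $r^2/4$. Comparison with spheres therefore gives, for $s<t$,
\begin{equation}\label{sphere}
\min_{|y-x|\le2\sqrt{t-s}}U(y,s)\ \le\ U(x,t)\ \le\ \max_{|y-x|\le2\sqrt{t-s}}U(y,s).
\end{equation}
In particular, $|U(x,t)-U(x,s)|\le2\sqrt{t-s}$.

\begin{remark}
The set $\Gamma(t)$ may acquire interior points, which reflects non-uniqueness of the evolution. For this reason we measure the error by the values of $U$. With the standard $U_0$, the set $\{|U(\cdot,t)|\le r\}$ is the region between the exact flows that start from the two parallel surfaces at distance $r$ from $\Gamma_0$.
\end{remark}

\section{Finite element method}\label{sec3}

A \emph{discrete surface} $\Gamma_h$ is a finite family of oriented plane convex polygons, called facets, whose oriented boundaries cancel. Self-intersections are allowed. Integrals over $\Gamma_h$ and the area $|\Gamma_h|$ are sums over the facets. The orthogonal projection onto the tangent plane of a facet is denoted by $P$. The \emph{winding number} $w$ of $\Gamma_h$ is the compactly supported, integer valued function whose distributional gradient is $Dw=-n_h\,ds$, with $n_h$ the oriented normal. The measure $|Dw|$ is bounded by the area measure of $\Gamma_h$. If $\Gamma_h$ is the boundary of a polyhedron, $w$ is its indicator function.

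Let $\tau=T/N$ and $t_m=m\tau$. In each step, $\Gamma_h^m$ is covered by simplices, called \emph{cells}, in one of the two ways described below. Let $V_h$ be the space of continuous piecewise affine functions on the cells, and $I_h$ the nodal interpolation. For $\eta\in V_h^3$, $\nabla\eta$ is the gradient within the cell. We write $\ol f$ for the cellwise constant function that equals the mean of the vertex values of $f$. Define
\begin{equation}\label{Qdef}
Q(v,\eta)=\ol{v\cdot\eta}+\tau\nabla v:\nabla\eta+P:\nabla\eta .
\end{equation}
The discrete problem is to find $v\in V_h^3$ such that
\begin{equation}\label{scheme}
\int_{\Gamma_h^m}Q(v,\eta)=0\qquad\text{for all }\eta\in V_h^3 .
\end{equation}
The new surface is
\begin{equation}\label{move}
\Gamma_h^{m+1}=X(\Gamma_h^m),\qquad X(x)=x+\tau v(x).
\end{equation}
The lumped mass term in \eqref{Qdef} is positive definite, so \eqref{scheme} has a unique solution.

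\medskip\noindent
\textbf{Method T (trace elements).} Fix a grid of cubes of side $h$ and split each cube into the six Kuhn tetrahedra. Each tetrahedron has one edge in each coordinate direction, and the partial derivatives of an affine function are the difference quotients along these edges. The facets of $\Gamma_h^m$ are cut along this mesh. Pieces of zero area are dropped, and a piece lying in a face is assigned to one adjacent tetrahedron. The cells are the tetrahedra that contain a piece. Thus \eqref{scheme} uses the spaces of \cite{ORG,OR}, in the full gradient form of \cite{DER}. For this method we assume $\tau\le h^{1/2}$.

\medskip\noindent
\textbf{Method D (parametric elements).} Here $\Gamma_h^m$ is a closed triangulated surface. Before each step it is subdivided conformingly, without changing its shape, so that all triangles have circumradius at most $h$. This is always possible, since nonobtuse subdivisions exist \cite{Sa}. These triangles are the cells, and \eqref{scheme} is Dziuk's scheme \cite{Dz} with mass lumping. As is customary, we assume that $X$ maps no triangle into a line. We add a speed limit: $v$ is the minimizer of
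\[
\int_{\Gamma_h^m}\tfrac12\ol{|v|^2}+\tfrac\tau2|\nabla v|^2+P:\nabla v\qquad\text{subject to }|v|\le\tau^{-3/5}\text{ at all vertices}.
\]
This is the solution of \eqref{scheme} whenever that solution obeys the limit. In general,
\begin{equation}\label{VI}
\int_{\Gamma_h^m}Q(v,\eta)\le0\qquad\text{if }v\cdot\eta>0\text{ at all vertices with }|v|=\tau^{-3/5},
\end{equation}
because $v-s\eta$ then satisfies the constraint for small $s>0$.

\medskip
In both methods every cell $K$ has diameter at most $2h$, and
\begin{equation}\label{interp}
\|\nabla(f-I_hf)\|_{L^\infty(K)}\le Ch\|\nabla^2f\|_{L^\infty(K)} .
\end{equation}
Indeed, the derivative of $f-I_hf$ in the direction of an edge vanishes somewhere on that edge. For a tetrahedron use the three coordinate edges. For a triangle use the two edges at the largest angle $\alpha$, and note that $\operatorname{diam}K/\sin\alpha$ is twice the circumradius.

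\subsection{Parameters and initial data}
We set
\begin{equation}\label{delta}
\delta=\max\{\tau^{1/10},(h^2/\tau)^{1/4}\},\qquad\lambda=\delta^{-3},\qquad\text{so that}\quad\sqrt\tau\le\delta^5,\quad h\le\delta^2\sqrt\tau .
\end{equation}
Throughout, $\delta$ is assumed to be sufficiently small. The winding number of $\Gamma_h^m$ is $w^m$. For $t_m\le t<t_{m+1}$ we put $\Gamma_h(t)=\Gamma_h^m$ and $w_h(t)=w^m$. The initial surface is required to satisfy
\begin{equation}\label{init}
|\Gamma_h^0|\le A,\qquad\Gamma_h^0\subset\{|U_0|\le\delta\},\qquad w^0=\one_{\Omega(0)}\ \text{ on }\{|U_0|>\delta\}.
\end{equation}

\subsection{Implementation aspects}
The matrix in \eqref{scheme} is the same for the three components of $v$. In Method~T it depends on the surface only through the areas $|\Gamma_h^m\cap K|$. The update \eqref{move} never cuts the surface, so a neck that pinches off in the exact flow remains as a thread of negligible area. Also, the number of facets grows in time, and we give no bound for it. The reconstruction step of section~\ref{sec7} removes both drawbacks.

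\section{Stability of the finite element method}\label{sec4}

We consider one step, starting from an arbitrary discrete surface $\Gamma_h$. Integrals without a domain are over $\Gamma_h$. We use the cellwise constant quantities
\[
a=\big(\ol{|v|^2}\big)^{1/2},\qquad b=|\nabla v|,\qquad E=a^2+\tau b^2 .
\]
On each cell, $|v|\le2a$ and $|v-\ol v|\le2hb$. By the inequality between the geometric and the arithmetic mean, the area ratio $J$ of $X$ satisfies
\begin{equation}\label{Jac}
J\le\tfrac12|P+\tau\nabla vP|^2\le1+\tau P:\nabla v+\tfrac12\tau^2b^2 .
\end{equation}
With $\eta=v$ in \eqref{scheme} or \eqref{VI} we obtain the familiar area estimate
\begin{equation}\label{area}
|X(\Gamma_h)|+\tau\int\big(a^2+\tfrac\tau2b^2\big)\le|\Gamma_h| .
\end{equation}

Our aim is a weighted version of \eqref{area}. A positive function $\phi\in C^3(\R^3)$ is called a \emph{weight} if
\[
|\nabla^j\phi|\le C_0\lambda^j\phi,\qquad j=1,2,3,
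\]
where $C_0$ is the absolute constant from Lemma~\ref{lemweight} below. Then $\phi(y)\le e^{C_0\lambda|x-y|}\phi(x)$. In particular, $\phi$ varies by a bounded factor on each cell. In sections~\ref{sec4} and \ref{sec5} all constants are absolute.

We call a cell \emph{fast} if $a>\tau^{-3/5}$, and \emph{slow} otherwise. Method~D has no fast cells. In Method~T they are negligible, as a test function of Moser type shows.

\begin{lemma}\label{lemfast}
Let $\Gamma_f$ be the part of $\Gamma_h$ that lies in fast cells. For every weight $\phi$,
\[
\int_{\Gamma_f}\phi\,(a+b)^3e^{\sqrt\tau a/4}\le C\tau^2\int\phi .
\]
\end{lemma}

\begin{proof}
Consider Method~T. Let $z$ be one of the six functions $\pm\sqrt\tau v_k$, $k=1,2,3$. By \eqref{scheme},
\[
\int\ol{z\chi}+\sum_{l=1}^3(\sqrt\tau\,\partial_lz+p_l)\sqrt\tau\,\partial_l\chi=0\qquad\text{for all }\chi\in V_h,
\]
with $p_l=\pm P_{kl}\in[-1,1]$. Take $\chi=I_h(\phi e^z)$. In a given cell, let $x,y$ be the ends of the edge in direction $l$, ordered so that $z(x)\ge z(y)$. Write $e^{z(x)}-e^{z(y)}=c\,(z(x)-z(y))$ with $e^{z(y)}\le c\le e^{z(x)}$. Then
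\[
\chi(x)-\chi(y)=\phi(x)c\,(z(x)-z(y))+(\phi(x)-\phi(y))e^{z(y)} .
\]
Hence $\sqrt\tau\,\partial_l\chi=\phi(x)c\,(\sqrt\tau\,\partial_lz+q_l)$ with $|q_l|\le C\lambda\sqrt\tau\le1$. For every real $\xi$ we have $(\xi+p_l)(\xi+q_l)\ge-1$, and $\phi(x)c\le4\ol{\phi e^z}$. It follows that $\int\ol{\phi(z-12)e^z}\le0$. Since $(13-z)e^z\le e^{12}$, we get $\int\ol{\phi e^z}\le C\int\phi$. Summing over the six choices of $z$ gives
\[
\int\phi\,e^{\sqrt\tau a/2}\le C\int\phi .
\]
On a fast cell, $\rho=\sqrt\tau a$ satisfies $\tau^{-1}\le\rho^{10}$. Moreover $a+b\le Ca/h\le C\tau^{-5/2}\rho$, because $h\ge\tau^2$. Thus $\tau^{-2}(a+b)^3\le C\rho^{98}\le Ce^{\rho/4}$, and the lemma follows.
\end{proof}

For an orthogonal projection $P$ of rank two, define
\[
L_P\phi=\frac{|P\nabla\phi|^2}{2\phi}-P:\nabla^2\phi .
\]

\begin{theorem}\label{thmstab}
Let $w$ and $w^+$ be the winding numbers of $\Gamma_h$ and $X(\Gamma_h)$. For both methods and every weight $\phi$,
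\begin{align}
\int_{X(\Gamma_h)}\phi+\frac\tau4\int\phi E&\le(1+C\tau\delta^{-2})\int\phi+\tau\int L_P\phi,\label{brakke}\\
\int_{\R^3}\phi\,|w^+-w|\,dx&\le C\int\phi .\label{swept}
\end{align}
\end{theorem}

\begin{proof}
We use the test function
\[
\eta=I_h(\phi v+\nabla\phi).
\]
It is allowed in \eqref{VI}, since $C_0\lambda<\tau^{-3/5}$. Thus $\int Q(v,\eta)\le0$ for both methods.

We expand $Q(v,\eta)$ at a point of $\Gamma_h$. Let $\Pi=I$ in Method~T and $\Pi=P$ in Method~D. By \eqref{interp} and the definition of a weight,
\begin{align*}
\nabla\eta&=\phi\nabla v+(v\otimes\nabla\phi+\nabla^2\phi)\Pi+\phi\,O(h\lambda b+h\lambda^2a+h\lambda^3),\\
\ol{v\cdot\eta}&=\phi a^2+v\cdot\nabla\phi+\phi\,O(h\lambda a^2+h\lambda b+h\lambda^2a).
\end{align*}
Consequently,
\begin{equation}\label{Qexp}
Q(v,\eta)=\phi E+v\cdot\nabla\phi+\phi\,P:\nabla v+v\cdot P\nabla\phi+P:\nabla^2\phi+\phi r_1,
\end{equation}
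where $|r_1|\le C(h\lambda E+h\lambda b+h\lambda^2a+h\lambda^3+\tau\lambda ab+\tau\lambda^2b)$.

On a slow cell, $\tau\lambda a\le\lambda\tau^{2/5}\le\delta$. Taylor's formula gives $\phi\circ X=\phi+\tau v\cdot\nabla\phi+\phi\,O(\tau^2\lambda^2a^2)$. Together with \eqref{Jac} this yields
\begin{equation}\label{Jexp}
\frac{(\phi\circ X)J-\phi}{\tau}\le v\cdot\nabla\phi+\phi\,P:\nabla v+\frac\tau2\phi b^2+\phi r_2,
\end{equation}
where $|r_2|\le C(\tau\lambda^2a^2+\tau\lambda ab+\tau^2\lambda ab^2)$. Since $|v|\le a+2hb$, we also have
\begin{equation}\label{young}
-v\cdot P\nabla\phi\le\frac12\phi a^2+\frac{|P\nabla\phi|^2}{2\phi}+C\phi\,h\lambda b .
\end{equation}
By \eqref{delta}, the remainder terms satisfy
\[
h\lambda E+\tau\lambda ab+\tau\lambda^2a^2+\tau^2\lambda ab^2\le C\delta E,\qquad
h\lambda b+h\lambda^2a+\tau\lambda^2b\le C\delta^{-1}\sqrt E,\qquad h\lambda^3\le\delta^{-2}.
\]
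Their total contribution is therefore at most $\phi(E/4+C\delta^{-2})$. Subtracting \eqref{Qexp} from \eqref{Jexp} and using \eqref{young}, we find on slow cells
\begin{equation}\label{pointw}
\frac{(\phi\circ X)J-\phi}{\tau}-Q(v,\eta)+\frac14\phi E-L_P\phi\le C\delta^{-2}\phi .
\end{equation}
On a fast cell we have $1\le\lambda\le a$ and $\phi\circ X\le\phi\,e^{\sqrt\tau a/4}$. There the left-hand side of \eqref{pointw} is at most $C\tau^{-1}\phi(a+b)^2e^{\sqrt\tau a/4}$. We integrate over $\Gamma_h$ and apply Lemma~\ref{lemfast} and $\int Q(v,\eta)\le0$. This proves \eqref{brakke}.

Since $|L_P\phi|\le C\lambda^2\phi$, estimate \eqref{brakke} implies $\tau\int\phi E\le C\int\phi$. At almost every point, $w^+-w$ is the signed number of preimages under the map $(x,s)\mapsto x+s\tau v(x)$ on $\Gamma_h\times[0,1]$. The Jacobian of this map is at most $\tau|v|(2+\tau^2b^2)$ in modulus. The area formula gives
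\[
\int_{\R^3}\phi\,|w^+-w|\,dx\le\int_0^1\!\!\int\phi(x+s\tau v)\,\tau|v|\,(2+\tau^2b^2).
\]
The slow cells contribute at most $C\int\phi(1+\tau E)$. The fast cells are covered by Lemma~\ref{lemfast}. This proves \eqref{swept}.
\end{proof}

\begin{remark}
No geometric property of $\Gamma_h$ enters these estimates. The structure of the Kuhn mesh and the condition $\tau\le h^{1/2}$ were used only in Lemma~\ref{lemfast}. If the speed limit of Method~D is imposed, Theorem~\ref{thmstab}, and hence Theorem~\ref{main1}, holds for trace elements on any shape regular tetrahedral mesh.
\end{remark}

\section{A weight adapted to the exact flow}\label{sec5}

We would like to use $e^{2\lambda|U|}$ as a weight, but $U$ is not smooth. The nonlinear equation \eqref{LS} does not survive mollification. We therefore first apply a sup-convolution that turns \eqref{LS} into a family of \emph{linear} inequalities with constant coefficients, one for each plane.

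\begin{lemma}\label{lemweight}
There is a smooth function $\phi$ on $\R^3\times[0,\infty)$ such that, with absolute constants $c,C,C_0>0$,
\begin{gather}
c\,e^{2\lambda|U|}\le\phi\le Ce^{2\lambda(|U|+\delta)},\label{w1}\\
|\partial_t^i\nabla^j\phi|\le C_0\lambda^{2i+j}\phi\qquad\text{for }2i+j\le4,\label{w2}\\
\phi_t+L_P\phi\le60\,\delta^{-2}\phi\qquad\text{for every orthogonal projection $P$ of rank two.}\label{w3}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma~\ref{lemU}, $W=\lambda|U|$ is a viscosity solution of the level set equation. Define
\[
\gamma(\xi)=-3\log\big(1-|\xi|^2/\delta^2\big),\qquad
\Psi(x,t)=\max_{|\xi|<\delta}\exp\big(W(x-\xi,t)-\gamma(\xi)\big).
\]
With $r=|\xi|^2/\delta^2$ and the spectral norm $\|\cdot\|$, one computes
\begin{equation}\label{gam}
|\nabla\gamma|^2=\frac{36r}{\delta^2(1-r)^2},\qquad\|\nabla^2\gamma\|=\frac{6(1+r)}{\delta^2(1-r)^2},\qquad
2\|\nabla^2\gamma\|-|\nabla\gamma|^2=\frac{12(1-2r)}{\delta^2(1-r)^2}\le\frac{12}{\delta^2}.
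\end{equation}
Fix $P$. We claim that, in the viscosity sense,
\begin{equation}\label{lin}
\Psi_t-P:\nabla^2\Psi\le30\,\delta^{-2}\Psi .
\end{equation}
Let $e^g$, with $g$ smooth, touch $\Psi$ from above at $(x_0,t_0)$, $t_0>0$. We have to show that at this point
\begin{equation}\label{goal}
g_t-P:\nabla^2g-|P\nabla g|^2\le30\,\delta^{-2}.
\end{equation}
Let $\xi$ be a maximizer for $\Psi(x_0,t_0)$ and put $y_0=x_0-\xi$. Near $(x_0,y_0,t_0)$ we have
\begin{equation}\label{two}
W(y,t)\le g(x,t)+\gamma(x-y),
\end{equation}
with equality at $(x_0,y_0,t_0)$. Varying $x$ gives $\nabla g=-\nabla\gamma(\xi)$ and $\nabla^2g\ge-\nabla^2\gamma(\xi)$. For any matrix $B$, substitute $x=x_0+B(y-y_0)$ in \eqref{two}. The right-hand side then touches $W$ from above at $(y_0,t_0)$. Its time derivative there is $g_t$, its gradient is $\nabla g$, and its Hessian is
\begin{equation}\label{hess}
B^T\nabla^2g\,B+(B-I)^T\nabla^2\gamma(\xi)(B-I).
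\end{equation}

Suppose $\xi\ne0$, so that $\nabla g\ne0$. Choose orthonormal bases $e_1,e_2$ of $(\nabla g)^\perp$ and $e_1,e_2'$ of the range of $P$, such that the angle $\alpha$ between $e_2$ and $e_2'$ is at most $\pi/2$. Then
\[
|P\nabla g|=|\nabla\gamma(\xi)|\sin\alpha,\qquad|e_2'-e_2|^2=2(1-\cos\alpha)\le2\sin^2\alpha .
\]
Take $B$ with $Be_1=e_1$ and $Be_2=e_2'$. From \eqref{visc} and \eqref{hess} we get $g_t\le P:\nabla^2g+2\|\nabla^2\gamma(\xi)\|\sin^2\alpha$. Now \eqref{gam} gives \eqref{goal}.

Suppose $\xi=0$, so that $\nabla^2\gamma(\xi)=6\delta^{-2}I$. Taking $B=0$ we get $g_t\le18\delta^{-2}$ from \eqref{visc}. The lower bound for $\nabla^2g$ gives $-P:\nabla^2g\le12\delta^{-2}$. Again \eqref{goal} holds, and \eqref{lin} is proved.

A continuous viscosity subsolution of a linear degenerate elliptic equation with constant coefficients is a subsolution in the sense of distributions \cite{Is}. We apply this in the variables $(x,t)$. Let $\kappa\ge0$ be smooth, with integral one and compact support in $B(0,1)\times(0,1)$. Then
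\[
\psi(x,t)=\int\kappa(y,s)\,\Psi(x+\lambda^{-1}y,t+\lambda^{-2}s)\,dy\,ds
\]
is smooth and satisfies \eqref{lin} pointwise, for every $P$. By Lemma~\ref{lemU} and \eqref{sphere}, the values of $\Psi$ in this integral differ from $\Psi(x,t)$ by a factor of at most $e^3$. Hence $\psi$ is comparable to $\Psi$, and differentiating the kernel gives $|\partial_t^i\nabla^j\psi|\le C\lambda^{2i+j}\psi$. Furthermore, $e^W\le\Psi\le e^{W+\lambda\delta}$. Thus $\phi=\psi^2$ satisfies \eqref{w1} and \eqref{w2}. Finally,
\[
\phi_t+L_P\phi=2\psi\,(\psi_t-P:\nabla^2\psi),
\]
which gives \eqref{w3}.
\end{proof}

\section{Discretization error analysis}\label{sec6}

Let $\phi$ be the function from Lemma~\ref{lemweight}, and set
\[
\phi^m=\phi(\cdot,t_m),\qquad S_m=\int_{\Gamma_h^m}\phi^m .
\]

\begin{lemma}\label{lemstep}
Let $w^+$ be the winding number of $X(\Gamma_h^m)$. Then
\[
\int_{X(\Gamma_h^m)}\phi^{m+1}\le(1+C\tau\delta^{-2})S_m,\qquad\int_{\R^3}\phi^{m+1}|w^+-w^m|\,dx\le CS_m .
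\]
Moreover, $S_0\le CAe^{4/\delta^2}$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thmstab} with the weight $\phi^{m+1}$, and use \eqref{w3} on each facet. By \eqref{w2}, $\phi^{m+1}\le2\phi^m$ and
\[
\phi^{m+1}-\tau\phi_t(\cdot,t_{m+1})\le(1+C\tau^2\lambda^4)\phi^m .
\]
Since $\tau\lambda^4\le\delta^{-2}$, the first two bounds follow. The last one follows from \eqref{init} and \eqref{w1}.
\end{proof}

This lemma will show that $\Gamma_h^m$ has almost no area where $|U|\gg\delta$. We must also exclude that the discrete surface loses pieces or disappears too early. For this we use that the winding number is an integer. Given $\beta\ge\delta$, let $G_m=\{|U(\cdot,t_m)|>\beta\}$.

\begin{lemma}\label{lemwind}
Let $w^0,\dots,w^N$ be integer valued functions of bounded variation. Assume that $w^0=\one_{\Omega(0)}$ on $G_0$ and
\begin{equation}\label{small}
|Dw^m|(G_m)+\|w^m-w^{m-1}\|_{L^1(G_m)}\le\eps\le\delta^4,\qquad1\le m\le N .
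\end{equation}
Then
\[
\int_{\{|U(\cdot,t_m)|>\beta+\delta\}}|w^m-\one_{\Omega(t_m)}|\,dx\le C\delta\eps,\qquad0\le m\le N .
\]
\end{lemma}

\begin{proof}
We show by induction that, if $|U(x,t_m)|>\beta+\delta$ and $B=B(x,\delta)$, then
\begin{equation}\label{ball}
\|w^m-\one_{\Omega(t_m)}\|_{L^1(B)}\le C_P\,\delta\,|Dw^m|(B).
\end{equation}
Here $C_P$ is the constant in the Poincar\'e inequality with a median. For $m=0$ this is clear.

Let $m\ge1$. Since $U$ is $1$-Lipschitz, $B\subset G_m$ and $\one_{\Omega(t_m)}$ equals a constant $j\in\{0,1\}$ on $B$. Let $k$ be an integer median of $w^m$ on $B$, so that $\|w^m-k\|_{L^1(B)}\le C_P\delta|Dw^m|(B)$. We have to show that $k=j$. By \eqref{sphere} there is a point $y$ with $|y-x|\le2\sqrt\tau\le\delta/2$ such that $U(y,t_{m-1})$ has the sign of $U(x,t_m)$ and at least its modulus. The induction hypothesis gives $\|w^{m-1}-j\|_{L^1(B(y,\delta))}\le C_P\delta\eps$. The ball $B'=B(x,\delta/2)$ lies in both balls, so
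\[
|k-j|\vol B'\le(2C_P\delta+1)\eps<\vol B' .
\]
Hence $k=j$, and \eqref{ball} holds. The lemma follows by summing \eqref{ball} over a cover with bounded overlap.
\end{proof}

We can now state our main result.

\begin{theorem}\label{main1}
Let $T,A>0$. There are constants $C_*=C_*(T)$ and $\delta_0=\delta_0(T,A)>0$ with the following property. Let $U$ solve \eqref{LS}, and let $\Gamma_h$ be computed by Method~T or Method~D from an initial surface satisfying \eqref{init}. Assume that $\delta$ in \eqref{delta} satisfies $\delta\le\delta_0$. Then for all $t\in[0,T]$, with $Z(t)=\{|U(\cdot,t)|\le C_*\delta\}$,
\begin{equation}\label{mainbound}
|\Gamma_h(t)\setminus Z(t)|+\int_{\R^3\setminus Z(t)}|w_h(t)-\one_{\Omega(t)}|\,dx\le e^{-1/\delta^2}.
\end{equation}
\end{theorem}

\begin{proof}
Lemma~\ref{lemstep} gives
\[
S_m+\int_{\R^3}\phi^m|w^m-w^{m-1}|\,dx\le CA\exp\big(C(1+T)\delta^{-2}\big),\qquad1\le m\le N .
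\]
Take $\beta=C_1\delta$ with $C_1\ge1$. By \eqref{w1}, $\phi^m\ge c\exp(2C_1\delta^{-2})$ on $G_m$. For $C_1=C_1(T)$ large and $\delta\le\delta_0(T,A)$ we obtain
\[
|\Gamma_h^m\cap G_m|+\|w^m-w^{m-1}\|_{L^1(G_m)}\le e^{-2/\delta^2}.
\]
This bounds the area term and implies \eqref{small}. Lemma~\ref{lemwind} then bounds the volume term. Finally, $|U(\cdot,t)-U(\cdot,t_m)|\le2\sqrt\tau\le\delta$ for $t_m\le t<t_{m+1}$. Thus \eqref{mainbound} holds with $C_*=C_1+2$.
\end{proof}

For $\tau\sim h$ we have $\delta\sim h^{1/10}$. The best value, $\delta\sim h^{1/7}$, is attained for $\tau\sim h^{10/7}$. We next express the result in terms of the enclosed region $\Omega_h(t)=\{w_h(t)\ne0\}$.

\begin{corollary}\label{cor}
Under the assumptions of Theorem~\ref{main1} the following holds.
\begin{itemize}
\item[a)] If $\tau\to0$ and $h^2/\tau\to0$, then $\vol(\Omega_h(t)\triangle\Omega(t))\to0$ at every time $t$ with $\vol\Gamma(t)=0$.
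\item[b)] Suppose that
\begin{equation}\label{thin}
\int_0^T\vol\{|U(\cdot,t)|\le r\}\,dt=O(r)\qquad\text{as }r\to0 .
\end{equation}
Then $\int_0^T\vol(\Omega_h(t)\triangle\Omega(t))\,dt=O(\delta)$.
\item[c)] For any $U$, condition \eqref{thin} holds for $U-s$ for almost every $s\in\R$. It holds for $U$ itself if $\Gamma_0$ is smooth with positive mean curvature and $U_0=\min\{d_0,1\}$.
\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{mainbound}, $\vol(\Omega_h(t)\triangle\Omega(t))\le\vol Z(t)+e^{-1/\delta^2}$. For small $\delta$ the sets $Z(t)$ are bounded, and they decrease to $\Gamma(t)$. This gives a) and b).

The image under $U$ of the Lebesgue measure on $\R^3\times[0,T]$ is locally finite away from the value of $U$ at infinity. It therefore has a finite density at almost every $s$, which is the first claim in c).

In the mean convex case, the surfaces $\{U_0=r\}$ move inward smoothly for a short time, with a speed bounded below uniformly in small $r$. Hence $\{U(\cdot,Cr)\le r\}\subset\{U_0\le-2r\}$ for a suitable $C$. By Lemma~\ref{lemU}, $\{U(\cdot,t+Cr)\le r\}\subset\{U(\cdot,t)<-r\}$ for all $t$. With $f(t)=\vol\{U(\cdot,t)\le r\}$, the integral in \eqref{thin} is at most $\int_0^T(f(t)-f(t+Cr))\,dt\le Cr\sup f$.
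\end{proof}

\section{A fully Eulerian method}\label{sec7}

We now add a reconstruction step to Method~T. After it, the surface is a level set of a piecewise affine function on the fixed mesh. It is then embedded, has at most one facet per tetrahedron, and can change its topology. The step follows the level contour reconstruction of Shin and Juric \cite{SJ}. We choose the contour level at random, in the spirit of Glimm's scheme \cite{Gl}, so that the coarea formula applies.

Assume $h^{2/3}\le\tau\le h^{1/2}$. Then $\delta=\tau^{1/10}$ and $h\le\delta^{15}$. Fix a smooth even function $k\ge0$ with integral one and support in $B(0,1)$. Put $\sigma=\delta^7$ and $k_\sigma=\sigma^{-3}k(\cdot/\sigma)$. Let $\theta_1,\dots,\theta_N$ be independent and uniformly distributed in $(0,1)$.

\medskip\noindent
\textbf{Method E.} Given $\Gamma_h^{m-1}=\partial\Omega_h^{m-1}$, solve \eqref{scheme} as in Method~T. Let $\tilde w^m$ be the winding number of $\tilde\Gamma^m=X(\Gamma_h^{m-1})$. With $I_h$ the interpolation on the whole mesh, set
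\[
\Phi^m=I_h(k_\sigma*\tilde w^m),\qquad\Omega_h^m=\{\Phi^m>\theta_m\},\qquad\Gamma_h^m=\partial\Omega_h^m .
\]
Almost surely $\theta_m$ is not a nodal value of $\Phi^m$, and then $\Gamma_h^m=\{\Phi^m=\theta_m\}$.

\begin{theorem}\label{main2}
Let $\Omega_h^0$ be a polyhedron whose boundary satisfies \eqref{init}. There are $C_*=C_*(T,k)$ and $\delta_0=\delta_0(T,A,k)>0$ such that for $\delta\le\delta_0$, with probability at least $1-e^{-1/\delta^2}$, Method~E satisfies
\[
\{U(\cdot,t_m)<-C_*\delta\}\subset\Omega_h^m\subset\{U(\cdot,t_m)\le C_*\delta\}\qquad\text{for all }0\le m\le N .
\]
\end{theorem}

\begin{proof}
Let $f=k_\sigma*\tilde w^m$ and $\mu=|D\tilde w^m|$. Then $|\nabla f|\le k_\sigma*\mu$. On the tetrahedron containing $x$ we have $|\nabla^2f|\le C\sigma^{-4}\mu(B(x,2\sigma))$. By \eqref{interp},
\[
|\nabla\Phi^m(x)|\le(k_\sigma*\mu)(x)+Ch\sigma^{-4}\mu(B(x,2\sigma)).
\]
Since $k$ is even, $k_\sigma*\phi^m\le(1+C\sigma^2\lambda^2)\phi^m$. Also $\sigma^2\lambda^2+h/\sigma\le2\delta^8=2\tau\delta^{-2}$. The coarea formula gives
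\begin{equation}\label{coarea}
\int_0^1\!\!\int_{\{\Phi^m=\theta\}}\phi^m\,d\theta\le\int_{\R^3}\phi^m|\nabla\Phi^m|\,dx\le(1+C\tau\delta^{-2})\int_{\tilde\Gamma^m}\phi^m .
\end{equation}
The level $\theta_m$ is independent of $\Phi^m$. Hence \eqref{coarea} and Lemma~\ref{lemstep} imply $\mathbb ES_m\le(1+C\tau\delta^{-2})\mathbb ES_{m-1}$.

The map $\tilde w^m\mapsto\Phi^m$ reproduces constants and is locally bounded in $L^1$ on the scale $\sigma$. The Poincar\'e inequality on balls of radius $3\sigma$ therefore gives
\[
\int_{\R^3}\phi^m|\Phi^m-\tilde w^m|\,dx\le C\sigma\int_{\tilde\Gamma^m}\phi^m .
\]
Since $w^{m-1}$ takes only the values $0$ and $1$, the mean of $|w^m-w^{m-1}|$ over $\theta_m$ is at most $|\Phi^m-w^{m-1}|$. Using Lemma~\ref{lemstep} again, we see that
\[
Y=\sum_{m=1}^N\Big(S_m+\int_{\R^3}\phi^m\big(|w^m-w^{m-1}|+|\tilde w^m-w^{m-1}|\big)\,dx\Big)
\]
satisfies $\mathbb EY\le CNA\exp(C(1+T)\delta^{-2})$, where $N=T\delta^{-10}$. By Markov's inequality, $Y\le e^{2/\delta^2}\mathbb EY$ outside an event of probability at most $e^{-2/\delta^2}$. Suppose this bound holds.

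As in the proof of Theorem~\ref{main1}, choose $\beta=C_1\delta$ so large that \eqref{small} and $\|\tilde w^m-w^m\|_{L^1(G_m)}\le\eps$ hold with $\eps=e^{-3/\delta^2}$. By Lemma~\ref{lemwind}, the $L^1$ norm of $\tilde w^m-\one_{\Omega(t_m)}$ on $\{|U(\cdot,t_m)|>\beta+\delta\}$ is at most $C\eps$. Consequently,
\[
|\Phi^m-\one_{\Omega(t_m)}|\le C\sigma^{-3}\eps\le e^{-2/\delta^2}\qquad\text{on }\{|U(\cdot,t_m)|>\beta+2\delta\}.
\]
The asserted inclusions follow with $C_*=C_1+2$, unless some $\theta_m$ lies within $e^{-2/\delta^2}$ of $0$ or $1$. The total probability of failure is at most $(1+2N)e^{-2/\delta^2}\le e^{-1/\delta^2}$.
\end{proof}

\begin{remark}
Method~E thus reproduces splitting and extinction. Suppose that $\{U(\cdot,t_m)\le C_*\delta\}$ has two components, each containing a point with $U<-C_*\delta$. Then $\Omega_h^m$ is disconnected, with the stated probability. If that set is empty, so is $\Omega_h^m$.
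\end{remark}

\section{A parabolic equation on the computed surface}\label{sec8}

Solving an equation on $\Gamma(t)$ requires more than the position of the surface. One also needs its area measure, its tangent planes and its velocity. In this section we consider Method~T and use the following assumption.

\begin{assumption}\label{ass}
The surface $\Gamma_0=\Gamma(0)$ is smooth, and $|\Gamma(t)\cap B(x,r)|\le Cr^2$ for all $x,r,t$. There is a compact set $\Sigma\subset\Gs\cap\{t>0\}$ with two properties.
\begin{itemize}
\item[a)] Near each point of $\Gs\setminus\Sigma$, the set $\Gs$ is the track of a smooth mean curvature flow, across which $U$ changes sign.
\item[b)] For every $\eps>0$, $\Sigma$ is covered by finitely many cylinders $B(x_i,r_i)\times(s_i-r_i^2,s_i+r_i^2)$ with $\sum r_i^2\le\eps$.
\end{itemize}
\end{assumption}

If $\Gamma_0$ has positive mean curvature and $U_0=\min\{d_0,1\}$, the assumption holds for every $T$. Indeed, White \cite{Wh} showed that these flows have bounded area ratios and that their singular set has parabolic Hausdorff dimension at most one.

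Let $\nu>0$, and let $u_0$ be bounded and continuous on $\R^3$. We consider
\begin{equation}\label{heat}
\dot u-\nu\Delta_\Gamma u=0\quad\text{on }\Gamma(t),\qquad u(\cdot,0)=u_0\quad\text{on }\Gamma_0,
\end{equation}
where $\dot u=u_t+\bH\cdot\nabla u$. For smooth surfaces, this is the operator studied in \cite[Theorem~7.1]{OR}. We call $u\in L^\infty(\Gs)$ a solution if
\begin{equation}\label{weak}
\int_0^T\!\!\int_{\Gamma(t)}u\,\big(\dot\chi-|\bH|^2\chi+\nu\Delta_\Gamma\chi\big)+\int_{\Gamma_0}u_0\chi=0
\end{equation}
for all smooth $\chi$ on $\Gs\setminus\Sigma$ that vanish near $\Sigma$ and near $t=T$.

\begin{lemma}\label{lemcont}
Under Assumption~\ref{ass}, problem \eqref{heat} has at most one solution, and
\begin{equation}\label{energy}
|\Gamma(t)|+\int_0^t\!\!\int_{\Gamma(s)}|\bH|^2=|\Gamma_0|\qquad\text{for all }t\in[0,T].
\end{equation}
\end{lemma}

\begin{proof}
For each cylinder in b), take a standard cutoff function that is $0$ on it and $1$ outside the cylinder of twice the radius. Let $\zeta$ be the minimum of these functions. The area bound gives
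\[
\int_0^T\!\!\int_{\Gamma(t)}\big(|\nabla\zeta|^2+|\zeta_t|\big)+\sup_t\int_{\Gamma(t)}(1-\zeta^2)\le C\eps .
\]
By the Leibniz formula,
\[
\frac d{dt}\int_{\Gamma(t)}\zeta^2=\int_{\Gamma(t)}2\zeta\zeta_t+2\zeta\bH\cdot\nabla\zeta-\zeta^2|\bH|^2 .
\]
Young's inequality and Fatou's lemma show that $\bH$ is square integrable. Letting $\eps\to0$ then gives \eqref{energy}.

The difference $u$ of two solutions is smooth on $\Gs\setminus\Sigma$ for $t<T$, by parabolic regularity, and it vanishes at $t=0$. The Leibniz formula, integration by parts and Young's inequality give
\[
\frac d{dt}\int_{\Gamma(t)}\zeta^2u^2\le\int_{\Gamma(t)}u^2\big(2|\zeta_t|+(1+2\nu)|\nabla\zeta|^2\big).
\]
Since $u$ is bounded, letting $\eps\to0$ shows that $u=0$.
\end{proof}

\subsection{Convergence of the geometry}
All limits below are taken as $\delta\to0$, with \eqref{init} and $|\Gamma_h^0|\to|\Gamma_0|$. Discrete quantities are piecewise constant in time, and $\iint$ stands for $\int_0^T\!\int_{\Gamma_h(t)}$. By \eqref{area}, $\iint(1+E)\le C$.

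Let $\mathcal N\subset\R^3\times[0,T]$ be a relatively open neighborhood of $\Gs\setminus\Sigma$, disjoint from $\Sigma$, on which the signed distance $d$ to $\Gamma(t)$ is smooth. On $\mathcal N$ we put $n=\nabla d$, $P_0=I-n\otimes n$ and $\bH=-(\Delta d)n$.

\begin{theorem}\label{main3}
Under Assumption~\ref{ass}, Method~T satisfies
\begin{equation}\label{meas}
\int_{\Gamma_h(t)}g\to\int_{\Gamma(t)}g\qquad\text{for every }t\in[0,T]\text{ and every bounded continuous }g.
\end{equation}
Moreover, for every nonnegative $\zeta\in C_c^\infty(\mathcal N)$,
\begin{equation}\label{strong}
\iint\tau b^2+\iint\zeta\big(|P-P_0|^2+|\ol v-\bH|^2\big)\to0 .
\end{equation}
\end{theorem}

\begin{proof}
Theorem~\ref{main1} has two consequences. First, $\iint g^2\to0$ for every continuous, compactly supported $g$ that vanishes on $\Gs$. Second, $w_h(t)\to\one_{\Omega(t)}$ in $L^1$. Here we use that $\vol Z(t)\to0$ and that $w_h(t)$ is bounded in $L^{3/2}$ by the Sobolev inequality. Lower semicontinuity of the variation gives
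\begin{equation}\label{lsc}
\liminf\int_{\Gamma_h(t)}g\ge\int_{\Gamma(t)}g\qquad\text{for continuous }g\ge0 .
\end{equation}

For $Y\in C_c^\infty(\mathcal N)^3$, the choice $\eta=I_hY$ in \eqref{scheme} yields
\begin{equation}\label{firstvar}
\Big|\iint\ol v\cdot Y+P:\nabla Y\Big|\le C_Y\iint(ha+\tau b+h)\to0 .
\end{equation}
Take $Y=\zeta d\,n$. Then $Y$ and $P:\nabla Y-\zeta|Pn|^2$ are bounded by a continuous, compactly supported function that vanishes on $\Gs$. Hence $\iint\zeta|P-P_0|^2=2\iint\zeta|Pn|^2\to0$.

Now let $0\le\zeta\le1$ and take $Y=\zeta\bH$. On $\Gs$ we have $P_0:\nabla Y=-\zeta|\bH|^2$. Thus \eqref{firstvar} gives $\iint\zeta\,\ol v\cdot\bH=\iint\zeta|\bH|^2+o(1)$, and therefore
\[
\iint|\ol v|^2=\iint|\ol v-\zeta\bH|^2+\iint(2\zeta-\zeta^2)|\bH|^2+o(1).
\]
We insert this into the sum of \eqref{area} over all steps, using $|\ol v|\le a$. With \eqref{lsc}, Fatou's lemma and \eqref{energy} we obtain
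\[
\limsup\Big(|\Gamma_h(T)|+\iint|\ol v-\zeta\bH|^2+\iint\frac\tau2b^2\Big)\le|\Gamma(T)|+\int_0^T\!\!\int_{\Gamma(t)}(1-\zeta)^2|\bH|^2 .
\]
We may choose $\zeta$ equal to one on any given compact subset of $\mathcal N$, and such that the last integral is arbitrarily small. Since $\liminf|\Gamma_h(T)|\ge|\Gamma(T)|$, this proves \eqref{strong} and $|\Gamma_h(T)|\to|\Gamma(T)|$. The same argument, with the sum stopped at the last $t_m\le t$, gives $|\Gamma_h(t)|\to|\Gamma(t)|$. Applying \eqref{lsc} to $\sup|g|\pm g$ yields \eqref{meas}.
\end{proof}

\subsection{Convergence for the heat equation}
Let $u^0=u_0$ on $\Gamma_h^0$. Given $u^m$ on $\Gamma_h^m$, find $u_h\in V_h$ such that
\begin{equation}\label{heath}
\int_{\Gamma_h^m}\ol{u_h\chi}+\nu\tau\nabla u_h\cdot\nabla\chi=\int_{\Gamma_h^m}u^m\,\ol\chi\qquad\text{for all }\chi\in V_h .
\end{equation}
Each facet then carries its value to the next time level, that is, $u^{m+1}\circ X=\ol{u_h}$.

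\begin{theorem}\label{main4}
Under Assumption~\ref{ass}, problem \eqref{heat} has a unique solution $u$, and
\[
\iint u_hg\to\int_0^T\!\!\int_{\Gamma(t)}ug\qquad\text{for every bounded continuous }g .
\]
\end{theorem}

\begin{proof}
We may assume $|u_0|\le1$. On a Kuhn mesh the matrix of \eqref{heath} is an M-matrix, and its row sums are the lumped masses. Hence $|u_h|\le1$ and $|u^m|\le1$ in all steps.

\smallskip\noindent
\emph{1. A discrete transport formula.} Let $f\in V_h$ satisfy $|f|\le1$. Let $v'\in V_h^3$ be obtained by projecting the nodal values of $v$ onto the ball of radius $\tau^{-1/2}$. We claim that, with integrals over $\Gamma_h^m$,
\begin{equation}\label{transp}
\Big|\int\ol f\,\frac{J-1}\tau+\ol f\,\ol v\cdot\ol{v'}+\ol{v'}\cdot P\nabla f\Big|\le C\int\sqrt\tau\,b\,\big(\sqrt E+|\nabla f|\big).
\end{equation}
We have $|J-1-\tau P:\nabla v|\le C\tau^2b^2$ and $|\nabla v'|\le b$. Since $v'=v$ on cells with $2\sqrt\tau a\le1$, also $|\nabla(v-v')|\le4\sqrt\tau ab$. So we may replace $(J-1)/\tau$ by $P:\nabla v'$ in \eqref{transp}. For $\eta=I_h(fv')$,
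\[
\nabla\eta=\ol f\,\nabla v'+\ol{v'}\otimes\nabla f+O(hb|\nabla f|),\qquad\ol{v\cdot\eta}=\ol f\,\ol v\cdot\ol{v'}+O(hab),
\]
and $\tau b|\nabla\eta|\le C(\tau b^2+\sqrt\tau\,b|\nabla f|)$. As $h\le\sqrt\tau$, equation \eqref{scheme} gives \eqref{transp}.

\smallskip\noindent
\emph{2. Energy bound.} Testing \eqref{heath} with $u_h$ gives
\[
\int\ol{u_h^2}+(\ol{u_h}-u^m)^2+2\nu\tau|\nabla u_h|^2\le\int(u^m)^2 .
\]
Furthermore, $\int_{\Gamma_h^{m+1}}(u^{m+1})^2\le\int\ol{u_h^2}\,J$. By \eqref{transp} with $f=I_h(u_h^2)$,
\[
\int\ol{u_h^2}\,(J-1)\le\nu\tau\int|\nabla u_h|^2+C\tau\int E .
\]
Summation over $m$ yields
\begin{equation}\label{uenergy}
\sum_m\int_{\Gamma_h^m}(\ol{u_h}-u^m)^2+\nu\iint|\nabla u_h|^2\le C .
\end{equation}

\smallskip\noindent
\emph{3. Passage to the limit.} Extend a test function from \eqref{weak} to $\chi\in C_c^\infty(\mathcal N)$, vanishing near $t=T$, with $n\cdot\nabla\chi=0$ on $\Gs$. We may assume $|\chi|\le1$. Put $\chi^m=\chi(\cdot,t_m)$. Telescoping the integrals of $u^m\chi^m$ gives $-\int_{\Gamma_h^0}u_0\chi^0=I_1+I_2+I_3$, where
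\[
I_1=\sum_m\int(\ol{u_h}-u^m)\chi^m,\quad
I_2=\sum_m\int\ol{u_h}\,\chi^m(J-1),\quad
I_3=\sum_m\int\ol{u_h}\,(\chi^{m+1}\circ X-\chi^m)J .
\]

In $I_1$ we replace $\chi^m$ by $\ol{\chi^m}$, and then $\ol{u_h}\,\ol{\chi^m}$ by $\ol{u_h\chi^m}$. The pointwise errors are $O(h|\ol{u_h}-u^m|+h^2|\nabla u_h|)$. By \eqref{uenergy} they sum to $O(h/\sqrt\tau)$. Thus \eqref{heath} gives
\[
I_1=-\nu\iint\nabla u_h\cdot\nabla\chi+o(1)=-\nu\iint\nabla u_h\cdot P\nabla\chi+o(1),
\]
where we used \eqref{strong} and $\nabla\chi=P_0\nabla\chi$ on $\Gs$. Next take $\eta=I_h(u_h\nabla\chi)$ in \eqref{scheme}. This shows that
\[
\Big|\iint\nabla u_h\cdot P\nabla\chi+\ol{u_h}\,(P:\nabla^2\chi+\ol v\cdot\nabla\chi)\Big|\le C\iint h(a+b)+(h+\tau b)(1+|\nabla u_h|)\to0 .
\]
By \eqref{strong},
\[
I_1=\nu\iint\ol{u_h}\,(P_0:\nabla^2\chi+\bH\cdot\nabla\chi)+o(1).
\]
On $\Gs$ the expression in parentheses equals $\Delta_\Gamma\chi$.

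For $I_2$ we apply \eqref{transp} with $f=I_h(u_h\chi^m)$, noting that $\ol f=\ol{u_h}\,\chi^m+O(h)$ and $|J-1|\le C(\tau b+\tau^2b^2)$. The time integral of the right-hand side of \eqref{transp} tends to zero by \eqref{strong} and \eqref{uenergy}. Near the support of $\chi$, and for small $\tau$, we have $|\ol{v'}-\bH|\le|\ol v-\bH|+2hb$. Hence $\ol{v'}-\bH$ and $P\ol{v'}$ tend to zero in $L^2$ there. It follows that
\[
I_2=-\iint\ol{u_h}\,\chi|\bH|^2+o(1).
\]

For $I_3$ we use Taylor's formula and $|\chi^{m+1}\circ X-\chi^m|\le C\min\{1,\tau(1+a)\}$. This gives
\[
I_3=\iint\ol{u_h}\,(\chi_t+\ol v\cdot\nabla\chi)+O\Big(\iint hb+\tau(1+a^2+b^2)\Big)=\iint\ol{u_h}\,(\chi_t+\bH\cdot\nabla\chi)+o(1).
\]

By \eqref{meas} and $|u_h|\le1$, every sequence of the measures $\ol{u_h}\,ds\,dt$ has a subsequence that converges weakly to a measure $u\,ds\,dt$ on $\Gs$ with $|u|\le1$. The three limits above show that $u$ satisfies \eqref{weak}. By Lemma~\ref{lemcont} the limit is unique, so the whole family converges. Finally, $\iint|u_h-\ol{u_h}|\le Ch$ by \eqref{uenergy}.
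\end{proof}

\section{Conclusions and outlook}\label{sec9}

A linear trace finite element method for mean curvature flow converges with an algebraic rate through arbitrary singularities, in the sense of Theorem~\ref{main1}. So does Dziuk's scheme with subdivision and a speed limit. With a level set reconstruction, the trace method works entirely on a fixed mesh and follows changes of topology. If the singular set is small, the surfaces computed by Method~T are accurate enough to carry a convergent discretization of the surface heat equation.

Several questions remain open. We do not expect the exponents in \eqref{delta} to be sharp, and Theorems~\ref{main3} and \ref{main4} give no rate. The proof of Theorem~\ref{main2} does not cover the fixed contour level $\theta_m=\frac12$, and we have not extended section~\ref{sec8} to Method~E. We also do not treat the conservative equation of \cite{OR}, which on a mean curvature flow reads $\dot u-|\bH|^2u=\nu\Delta_\Gamma u$. Its solutions can concentrate at singular points, as they do on a shrinking sphere, so a convergence theory would have to account for the mass that reaches the singular set.

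\end{document}
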